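# The defocusing Ablowitz–Ladik equation and the loss of phase coherence in Gibbs states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every finite-range generalized Gibbs state of the defocusing Ablowitz–Ladik equation, the correlation of the field at space-time distance $T$ is $O(\exp(-T/(\log T)^A))$. This covers thermal equilibrium at all temperatures and all strengths of the nonlinearity. The estimate holds for every local polynomial with nonzero $U(1)$ charge, both on the infinite lattice and for periods larger than a multiple of $T$. At finite temperature we also prove an exponential lower bound for the supremum of the field correlation over space, so that only the logarithmic factor is left undetermined.

## 1. Introduction

After a time-dependent change of phase, the defocusing Ablowitz–Ladik (AL) equation [AL] takes the form
$$\dot\alpha_n=i\rho_n^2(\alpha_{n+1}+\alpha_{n-1}),\qquad \rho_n^2=1-|\alpha_n|^2,\tag{1.1}$$
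with $\alpha_n$ in the unit disk $\mathbb D$. Nenciu [N] identified the $\alpha_n$ with Verblunsky coefficients. For data of period $p$, Li and Nenciu [LN] wrote (1.1) as an isospectral flow of Floquet CMV matrices, constructed action-angle variables, and solved the equation by factorization.

At fixed $p$ the motion is therefore recurrent. Statistical mechanics asks what is seen when $p$ is large and the data are drawn from a Gibbs state. The Gibbs states of (1.1) were studied by Spohn [Sp] and by Grava and Mazzuca [GM]. Their most basic dynamical quantity is the field correlation
$$S(n,t)=\mathbb E\big[\alpha_n(t)\,\overline{\alpha_0(0)}\big].\tag{1.2}$$
For the linearized equation, each spatial Fourier mode of $S$ has constant modulus in time. The question is whether an integrable nonlinearity destroys this coherence, and how fast.

The field is not invariant under $\alpha\mapsto e^{is}\alpha$, so it is orthogonal to all the conserved densities, and linearized hydrodynamics does not determine its decay. For such order parameters the ballistic fluctuation theory of Doyon and Myers [DM] predicts exponential decay. Exponential asymptotics are known for models that reduce to free fermions, notably the XX chain [IIKS], [DD]. For interacting classical lattices, Aggarwal and Nicoletti [AN1], [AN2] have recently obtained the equilibrium fluctuations and the hydrodynamic limit of the Toda lattice. Those results concern conserved fields, whose correlations decay like a power. Damping of the field itself was proved by Lukkarinen and Spohn [LS] for the weakly nonlinear Schrödinger lattice in dimension at least four, on a short interval of kinetic time. We know of no earlier proof of rapid decay of (1.2) as $t\to\infty$ at a fixed strength of the nonlinearity.

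We prove that for every Gibbs state of finite range there are constants $A,C$ with
$$|S(n,t)|\le C\exp\Big(-\frac{T}{(\log T)^A}\Big),\qquad T=|n|+|t|\ge3.\tag{1.3}$$
The same holds for all charged local polynomials (Theorem 5.1). For thermal states at finite temperature we add a lower bound (Theorem 6.2), which gives
$$\sup_n|S(n,t)|=\exp\big(-|t|^{1+o(1)}\big),\qquad |t|\to\infty.\tag{1.4}$$
Outside the cone swept out by the quasi-particles, our upper bound is purely exponential. Inside the cone we do not remove the logarithm, and we do not identify a decay rate.

The plan of the paper is the following. Section 2 introduces the Gibbs states and recalls some facts about orthogonal polynomials. In Section 3 we pass to a half-line, where the spectral measure of the CMV matrix is a gamma process. For Jacobi matrices, a representation of this kind is due to Nakano, Trinh and Trinh [NTT], and we follow their approach, starting from the model of Killip and Nenciu [KN]. The eigenvalues and the logarithms of their weights then form a Poisson process on a cylinder. Each space-time point corresponds to a curve on this cylinder, given by the dressing transformation of [Sp]. In Section 4 we show that a point far below the curve acts on $\alpha_n(t)$ in two ways only: it contributes a phase, and it displaces the points near the curve.

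Section 5 proves the main theorem. Many points lie between the curves of $(0,0)$ and $(n,t)$, and their phases ought to cancel. The difficulty is that their displacements also change the field by an amount of order one. We remove most of the displacements by a change of variables. What remains concerns only quasi-particles with velocity close to $n/t$, and Jensen's formula shows that these cannot compensate the phases. In the Hoeffding decomposition [H], the observable then has high degree while the Jacobian has low degree, so the two are almost orthogonal. This use of degree is familiar from noise sensitivity [BKS]. Section 6 contains consequences for $S(n,t)$ and the lower bound.

## 2. Preliminaries

Throughout, we fix $\beta>0$ and a real trigonometric polynomial $Q$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$, which we identify with the unit circle. Positive constants $c,C$ may depend on $\beta$, $Q$ and the observable $F$ below. We put
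$$K(\theta)=\log|1-e^{i\theta}|^2=-\sum_{k\ne0}\frac{e^{ik\theta}}{|k|},\qquad V(\theta)=2\sin\theta.\tag{2.1}$$
Convolution on $\mathbb T$ is taken with respect to $d\theta$.

**Lemma 2.1.** *Suppose that two $\overline{\mathbb D}$-valued sequences satisfy (1.1) at the sites $|j-j_0|\le r$ and agree there at time $0$. Then at site $j_0$ and time $t$ they differ by at most $2(6|t|)^{r+1}/(r+1)!$.*

*Proof.* The right side of (1.1) involves only nearest neighbours and is $6$-Lipschitz in the supremum norm. Iterate the integral equation $r+1$ times. $\square$

Hence (1.1) has a unique global flow on $\overline{\mathbb D}^{\mathbb Z}$, and also on the half-line $n\ge0$ with $\alpha_{-1}=-1$.

Let $\sigma$ be the probability measure $\frac\beta\pi(1-|\alpha|^2)^{\beta-1}d^2\alpha$ on $\mathbb D$. For even $p$, let $\mathcal E(h)$ be the $p\times p$ Floquet CMV matrix. The periodic Gibbs state is
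$$d\mathbb P_p=Z_p^{-1}\,e^{-\operatorname{tr}Q(\mathcal E(1))}\prod_{j=0}^{p-1}d\sigma(\alpha_j).\tag{2.2}$$
It is invariant under (1.1), because $\prod\rho_j^{-2}d^2\alpha_j$ is the Liouville measure, while $\prod\rho_j$ and the spectrum of $\mathcal E(1)$ are conserved [LN]. It is also invariant under the shift $(\tau\alpha)_j=\alpha_{j+1}$ and under the gauge transformations $\alpha\mapsto e^{is}\alpha$. Thermal equilibrium at inverse temperature $\gamma$ is the case $Q=\gamma\cos\theta$.

For large $p$ the energy in (2.2) equals $\sum_{j=0}^{p-1} Q(\mathcal E)_{jj}$, where $\mathcal E$ is the extended CMV matrix. Since $\mathcal E$ is unitary and five-diagonal, this is a bounded interaction of finite range. On the half-line we use the energy $\sum_{j\ge0}Q(\mathcal C)_{jj}$, where $\mathcal C$ is the one-sided CMV matrix.

**Lemma 2.2.** *Suppose that two measures have the same Gibbs conditional distributions, of the above form, on an interval $\mathcal I$. Consider the sites of $\mathcal I$ at distance at least $\ell$ from every lattice site outside $\mathcal I$. The two marginals on this set differ by at most $Ce^{-c\ell}$ in total variation.*

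*Proof.* Group the sites into blocks longer than the range. Given the outside, the blocks form a Markov chain whose transition densities are bounded above and below. A change of the left boundary condition does not affect the left-to-right transition kernels, so Doeblin's coupling applies. Then change the right boundary condition in the same way. $\square$

It follows that $\mathbb P_p$ converges to a state $\mathbb P$ on $\mathbb D^{\mathbb Z}$, and that there is a unique half-line state $\mathbb P_+$. By Lemma 2.1, $\mathbb P$ inherits the invariance properties of $\mathbb P_p$.

A *local polynomial* is a polynomial in finitely many $\alpha_j,\bar\alpha_j$. A function has *charge* $q\in\mathbb Z$ if $F(e^{is}\alpha)=e^{iqs}F(\alpha)$. For a function $G$ of finitely many variables in $\overline{\mathbb D}$, we write $\|G\|$ for the sum of $\sup|G|$ and the Lipschitz constant of $G$ in the supremum norm.

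We next recall two facts about orthogonal polynomials (see [Si] for background). Let $\mu=\sum_{i\in I}w_i\delta_{\theta_i}$ be a finite measure with distinct atoms. Write $z_i=e^{i\theta_i}$ and $K_{ij}=K(\theta_i-\theta_j)$. On the $k$-element subsets $S\subset I$, define the probability distribution
$$\pi_k(S)\ \propto\ \exp\Big(\sum_{i\in S}\log w_i+\frac12\sum_{i\ne j\in S}K_{ij}\Big).\tag{2.3}$$
Heine's formula for the monic orthogonal polynomials, and the formula for the one-point function, read
$$\Phi_k(z)=\sum_S\pi_k(S)\prod_{i\in S}(z-z_i),\qquad \pi_k(i\in S)=w_i\sum_{l<k}\frac{|\Phi_l(z_i)|^2}{\|\Phi_l\|_\mu^2}.\tag{2.4}$$
Thus $\alpha_{k-1}=-\overline{\Phi_k(0)}$ equals
$$U_k(I,w):=-\sum_S\pi_k(S)\prod_{i\in S}(-\bar z_i).\tag{2.5}$$
We set $U_k=0$ if $k<0$ or $k>|I|$. In all cases $|U_k|\le1$.

The second fact is that, for $\mu$ of infinite support, the Verblunsky coefficients of $e^{tV}\mu$ solve (1.1) on the half-line. This is Golinskii's theorem [G] that $e^{2t\cos\theta}\mu$ solves the Schur flow $\dot\alpha_n=\rho_n^2(\alpha_{n+1}-\alpha_{n-1})$, after the rotation $\alpha_n\mapsto i^{n+1}\alpha_n$.

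## 3. Gibbs states, gamma processes and threshold curves

In this section we express the correlations in terms of a Poisson process. We use two published results.

**(KN)** [KN, Proposition 4.2]. Let $s>0$. Let $\alpha_0,\dots,\alpha_{M-1}$ be independent, with $\alpha_{M-1}$ uniform on the circle and the other $\alpha_j$ of density proportional to $(1-|\alpha|^2)^{s(M-j-1)-1}$. Then the atoms of the corresponding measure have joint density proportional to $\prod_{i<j}|z_i-z_j|^{2s}$. The weights are independent of the atoms and are Dirichlet$(s,\dots,s)$.

**(HL)** [HL, Theorem 1.1 and Proposition 2.1]. Let $M$ points on $\mathbb T$ have density proportional to $\prod_{i<j}|z_i-z_j|^{2\beta/M}\prod_ie^{-Q(\theta_i)}$. As $M\to\infty$, their empirical measure converges in probability to $\beta^{-1}m(\theta)d\theta$. Here $m$ is bounded above and away from zero, and
$$\log m-K*m+Q=\text{const},\qquad \int m=\beta.\tag{3.1}$$

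**Proposition 3.1.** *The function $m$ is real analytic. There are linearly independent real analytic functions $a>0$ and $b$ such that $X=Na+tb$ satisfies*
$$X-K*(mX)=tV+\text{const},\qquad \int mX=N\tag{3.2}$$
*for all real $N,t$.*

*Proof.* By (3.1), $m$ is continuous. The operator $\mathcal Lf=f-K*(mf)$ on $C(\mathbb T)$ is a compact perturbation of the identity. By (2.1),
$$\int mf\,\mathcal Lf\ge\int mf^2,\tag{3.3}$$
so $\mathcal L$ is invertible.

The curve $s\mapsto\log m(\cdot+s)$ is a continuous branch of solutions of the first equation in (3.1), with $Q$ replaced by $Q(\cdot+s)$. The linearization of this equation is $\mathcal L$. By the analytic implicit function theorem, the curve is analytic in $s$, so $m$ is analytic. Likewise $(\mathcal L^{-1}f)(\cdot+s)$ is analytic in $s$ whenever $f$ is analytic.

Let $f=\mathcal L^{-1}1$. Then $\int mf>0$ by (3.3). Applying the Fourier multiplier $|\partial_\theta|$ to $\mathcal Lf=1$ gives
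$$|\partial_\theta|f+2\pi mf=\int mf .$$
At a minimum of $f$ we have $|\partial_\theta|f\le0$, so $f>0$. Now take $a=f/\int mf$ and $b=\mathcal L^{-1}V-a\int m\mathcal L^{-1}V$. These are independent because $1$ and $V$ are. $\square$

We call the graph of $X$ a *threshold curve*, and $v=-b/a$ the *effective velocity*. For $Q=0$ one finds $a=1/\beta$ and $b=2\sin\theta/(1+\beta)$.

**Lemma 3.2.** *There is an integer $k_0\ge1$ such that, for small $s>0$ and $T=|n|+|t|>0$, the set $\{\theta:|na+tb|<sT\}$ is a union of at most $C$ arcs of total length at most $Cs^{1/k_0}$.*

*Proof.* The functions $u=(na+tb)/T$ form a compact family of nonzero analytic functions. Hence $\sum_{j\le k_0}|u^{(j)}|\ge c$ on $\mathbb T$ for some $k_0$. So $\mathbb T$ splits into boundedly many arcs, on each of which one derivative of order at most $k_0$ is bounded away from zero. Apply Rolle's theorem and the van der Corput sublevel estimate on each arc. $\square$

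**Proposition 3.3.** *Let $\{(\theta_i,x_i)\}$ be the Poisson process on $\mathbb T\times\mathbb R$ with intensity $m(\theta)\exp(-e^{-x})\,d\theta\,dx$. Then the Verblunsky coefficients of $\mu=\sum_ie^{-x_i}\delta_{\theta_i}$ have law $\mathbb P_+$.*

*Proof.* Take $s=\beta/M$ in (KN), and reweight by $\exp(-\sum_iQ(\theta_i))$. The exponent is minus the trace of $Q$ of the finite CMV matrix. For fixed $R$, the conditional law of $\alpha_0,\dots,\alpha_R$ given the other coefficients converges to that of $\mathbb P_+$, in total variation and uniformly in the condition. By Lemma 2.2, the coefficients converge in law to $\mathbb P_+$ as $M\to\infty$.

They are also the coefficients of $\mu_M=\sum_i\gamma_i\delta_{\theta_i}$, where the $\gamma_i$ are independent Gamma$(\beta/M)$ variables, independent of the atoms. For continuous $f\ge0$, (HL) gives
$$\mathbb E\,e^{-\int fd\mu_M}=\mathbb E\exp\Big(-\frac\beta M\sum_i\log(1+f(\theta_i))\Big)\longrightarrow\exp\Big(-\int m\log(1+f)\Big).$$
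The limit is the Laplace functional of $\mu$. Finally, each Verblunsky coefficient is weakly continuous at measures of infinite support. $\square$

Let $T=|n|+|t|$ be large. For large constants $\Lambda_0$ and $\Lambda$, chosen in this order, put
$$N_0=2\lceil\Lambda_0T\rceil,\quad N_1=N_0+n,\quad t_0=0,\quad t_1=t,\quad X_\nu=N_\nu a+t_\nu b\quad(\nu=0,1).$$
Since $a>0$, we may assume $10T\le X_\nu\le(\Lambda-10)T$. Let $\Pi=\{(\theta_i,x_i)\}_{i\in I}$ be the finite Poisson process with intensity
$$m(\theta)g(x)\,d\theta\,dx,\qquad g(x)=\begin{cases}\exp(-e^{-x}),&x<T,\\ 1,&T\le x\le\Lambda T,\\ 0,&x>\Lambda T.\end{cases}\tag{3.4}$$
Define
$$w_i^\nu=e^{-x_i+t_\nu V(\theta_i)},\qquad \alpha_j^\nu=U_{N_\nu+j+1}(I,w^\nu).\tag{3.5}$$

**Proposition 3.4.** *Let $F$ be a local polynomial, and let $G$ depend on the sites $|j|\le T$, with $\|G\|\le1$. If $\Lambda_0$ and $\Lambda$ are large enough, then*
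$$\mathbb E\big[F(\tau^n\alpha(t))\overline{G(\alpha(0))}\big]=\mathbb E\big[F(\alpha^1)\overline{G(\alpha^0)}\big]+O(e^{-T}).\tag{3.6}$$
*The left side may be taken under $\mathbb P$, or under $\mathbb P_p$ with $p\ge\Lambda T$.*

*Proof.* By Lemma 2.1, up to an error $O(e^{-T})$ the observable on the left is a function of the initial data in $[-CT,CT]$. The same function serves for the periodic flow and, after translation by $N_0$, for the half-line flow. Lemma 2.2 and Proposition 3.3 therefore give (3.6), with the process of Proposition 3.3 in place of $\Pi$.

We now delete the points with $x_i>\Lambda T$. Only indices $k\le CT$ occur, with $C$ independent of $\Lambda$. The marginal of $\mathbb P_+$ on $k$ sites has density at most $C^k$ with respect to $\sigma^{\otimes k}$, so $\mathbb E\prod_{j<k}\rho_j^{-\beta}\le C^k$. The mass $\mu(\mathbb T)$ is Gamma$(\beta)$. Hence, with probability $1-O(e^{-T})$, for all relevant $l$,
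$$\|\Phi_l\|_\mu^2=\mu(\mathbb T)\prod_{j<l}\rho_j^2\ge e^{-CT}.$$
By the minimizing property of monic orthogonal polynomials, the same bound holds for $e^{tV}\mu$ with another $C$. Also $|\Phi_l|\le2^l$ on the circle. So (2.4) bounds the $\pi_k$-probability that $S$ contains a point with $x_i>\Lambda T$ by
$$e^{CT}\sum_{x_i>\Lambda T}e^{-x_i},$$
whose mean is at most $\beta e^{(C-\Lambda)T}$. Deleting these points amounts to conditioning $\pi_k$ on their absence, so it costs $O(e^{-T})$ for large $\Lambda$.

The truncated intensity differs from (3.4) by a measure of mass at most $\beta e^{-T}$. The two processes can thus be coupled to agree with probability $1-O(e^{-T})$. $\square$

## 4. Analytical properties of the Verblunsky coefficients

We now study how $U_k$ depends on the atoms and the weights. Let $U_k^*$ denote (2.5) with $\bar z_i$ replaced by $z_i$. Both $U_k$ and $U_k^*$ are rational in $w$, and $U_k^*=\overline{U_k}$ for positive weights.

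**Proposition 4.1.** *Let $I$ be finite. Then $U_k$ and $U_k^*$ are holomorphic where all $\operatorname{Re}w_i>0$. They are bounded by $\sqrt2$ where all $|\arg w_i|\le\pi/4$.*

*Proof.* Only the case $0<k<|I|$ needs proof. Put $\langle P,R\rangle=\sum_iw_iP(z_i)\overline{R(z_i)}$. By the Cauchy–Binet formula, the normalizing constant in (2.3) is $\det(\langle z^j,z^l\rangle)_{0\le j,l<k}$. This matrix has positive definite real part, so the determinant does not vanish.

By analytic continuation, the polynomial $\Phi=\Phi_k$ in (2.4) still satisfies $\langle\Phi,z^l\rangle=0$ for $0\le l<k$. The reversed polynomial $\Phi^*(z)=z^k\overline{\Phi(1/\bar z)}$ has coefficient $\overline{\Phi(0)}$ at $z^k$. Therefore
$$\langle\Phi,\Phi^*\rangle=\Phi(0)\langle\Phi,\Phi\rangle .$$
Since $|\Phi^*|=|\Phi|$ on the circle, for $|\arg w_i|\le\pi/4$ we get
$$|U_k^*|=|\Phi(0)|\le\frac{\sum_i|w_i||\Phi(z_i)|^2}{\sum_i\operatorname{Re}w_i\,|\Phi(z_i)|^2}\le\sqrt2 .$$
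For $U_k$, conjugate the $z_i$. $\square$

Next we show that the points far from a threshold curve can be frozen. Fix $\nu\in\{0,1\}$, omit it from the notation, and put $d_i=x_i-X(\theta_i)$.

**Proposition 4.2.** *There is $\eta_0>0$ such that the following holds for large $T$ and $T^{-1/8}\le\eta\le\eta_0$, outside an event of probability $CTe^{-c\eta^4T}$. Let $|k-N|\le\eta^2T/2$. Let $I=I^-\cup I^0\cup I^+$ be any partition with $d_i<-\eta T$ on $I^-$ and $d_i>\eta T$ on $I^+$. Then*
$$\Big|U_k(I,w)-\prod_{j\in I^-}(-\bar z_j)\;U_{k-|I^-|}(I^0,\widetilde w)\Big|\le e^{-\eta T/4},\qquad \widetilde w_i=w_i\exp\sum_{j\in I^-}K_{ij}.\tag{4.1}$$

*Proof.* Put $\varepsilon=\eta^2$, $\ell=\log(1/\varepsilon)$, $S_*=\{i:d_i<0\}$, and
$$K^\varepsilon(\theta)=\log|1-(1-\varepsilon)e^{i\theta}|^2,\qquad e_i=\sum_{j\in S_*\setminus i}K_{ij}-K*(mX)(\theta_i).$$
The kernel $K^\varepsilon$ is negative semidefinite, and $|K^\varepsilon|\le2\ell$. We claim that the following hold outside an event of the stated probability.

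1. $|I|\le CT$, $\big||S_*|-N\big|\le\varepsilon T/2$, and $|e_i|\le\varepsilon T$ for all $i$.
2. $\sum_{j\ne i}|K-K^\varepsilon|(\theta_i-\theta_j)\le C\varepsilon T$ for all $i$.
3. For $\varepsilon T\le s\le T$, each of the sets $\{i:0<\pm d_i\le s\}$ has between $\beta s/4$ and $4\beta s$ elements.

The counting statements are Poisson tail bounds, applied in (3) to dyadic $s$. For fixed $\theta$, the sum $\sum_{j\in S_*}K(\theta-\theta_j)$ has mean $K*(mX)(\theta)+O(1)$. Since $K^2e^{|K|/4}$ is integrable, its centered logarithmic moment generating function is at most $CTy^2$ for $|y|\le1/4$. This gives a deviation probability $2e^{-c\varepsilon^2T}$. For (2), note that
$$|K-K^\varepsilon|\le2\varepsilon+\log\big(1+\varepsilon^2|1-e^{i\theta}|^{-2}\big),\qquad\text{so}\qquad\int\big(e^{|K-K^\varepsilon|/4}-1\big)d\theta\le C\varepsilon,$$
and use the exponential Chebyshev inequality. The Mecke formula passes from fixed $\theta$ to all $\theta_i$ at the cost of a factor $CT$. This proves the claim, and the rest of the argument is deterministic.

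Describe a set $S$ by $B=S\triangle S_*$, and put $s_i=\operatorname{sgn}d_i$. The condition $|S|=k$ becomes $\sum_{i\in B}s_i=k-|S_*|$. In particular, the constant in (3.2) contributes the same factor to the weight of every $S$. Expanding (2.3) around $S_*$ gives $\pi_k(S)\propto e^{E(B)}$, where
$$E(B)=\sum_{i\in B}(-|d_i|+s_ie_i)+\frac12\sum_{i\ne j\in B}s_is_jK_{ij}.$$
By (2), for all $i$ and $B$,
$$\sum_{j\in B\setminus i}|K_{ij}|\le2\ell|B|+C\varepsilon T.\tag{4.2}$$
By (1), (2) and the negativity of $K^\varepsilon$,
$$E(B)\le\sum_{i\in B}(C_1\varepsilon T-|d_i|).$$
By (1) and (3), there is an admissible $B_0$ with at most $\varepsilon T$ elements, all with $|d_i|\le C\varepsilon T$. By (4.2), $E(B_0)\ge-C\ell\varepsilon^2T^2$. On the other hand, (1) and (3) give
$$\sum_{|B|\ge R}e^{E(B)}\le e^{-R\varepsilon T}\prod_{i\in I}\big(1+e^{(C_1+1)\varepsilon T-|d_i|}\big)\le e^{-R\varepsilon T+C\varepsilon^2T^2}.$$
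Taking $R=C_2\ell\varepsilon T$ with $C_2$ large, we obtain $\pi_k(|B|\ge R)\le e^{-\varepsilon^2T^2}$.

Suppose now that $|B|<R$ and that some $i\in B$ has $|d_i|>\eta T$. By (3) there is $j\notin B$ with $s_j=s_i$ and $|d_j|\le CR$. Replacing $i$ by $j$ gives an admissible set $B'$. By (1) and (4.2),
$$E(B')-E(B)\ge\eta T-C\ell^2\varepsilon T\ge\eta T/2$$
if $\eta_0$ is small. Each $B'$ arises from at most $|I|^2$ sets $B$. Consequently
$$\pi_k\big(I^-\subset S\subset I^-\cup I^0\big)\ge1-e^{-\varepsilon^2T^2}-|I|^2e^{-\eta T/2}.$$
Conditioned on this event, $S\setminus I^-$ has the distribution (2.3) for $(I^0,\widetilde w)$. This proves (4.1). $\square$

In (4.1), a frozen point at angle $\theta$ multiplies an observable of charge $q$ by $\pm e^{-iq\theta}$. It also shifts $\log w_i$ by $K(\theta-\theta_i)$. The last result of this section says that these two effects cannot cancel if the $\theta_i$ are confined to a small set. From now on, $L=\log T$.

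**Proposition 4.3.** *Let $q\ne0$ be a fixed integer. Let $\Sigma$ be a union of at most $C$ arcs of total length at most $CL^{-2}$. Let $\theta_1,\dots,\theta_r\in\Sigma$ with $r\le T$, and let $\xi\in\mathbb R^r$ with $\|\xi\|_1\le T$. Put*
$$\varphi(\theta)=-q\theta+\sum_{j=1}^r\xi_jK(\theta-\theta_j).\tag{4.3}$$
*For large $T$ there is an arc $\mathcal J$, disjoint from $\Sigma$, such that*
$$\inf_{\lambda\in\mathbb C}\int_{\mathcal J}|e^{i\varphi}-\lambda|^2d\theta\ge cL^{-12}.$$

*Proof.* We have $\varphi'(\theta)=f(e^{i\theta})$, where
$$f(z)=-q+i\sum_j\xi_j\frac{z+z_j}{z-z_j}.$$
This rational function has no poles in $\mathbb D$. Since the $\xi_j$ are real, $|f(0)|\ge|q|\ge1$. Jensen's formula gives $\int_{\mathbb T}\log|\varphi'|\ge0$.

Let $\Sigma'$ be the $L^{-2}$-neighbourhood of $\Sigma$, so that $|\Sigma'|\le CL^{-2}$. We have $\int|\varphi'|^{1/2}\le C(1+\sum_j|\xi_j|^{1/2})\le CT$. Concavity of the logarithm then gives $\int_{\Sigma'}\log|\varphi'|\le C/L$. Hence $|\varphi'(\theta_*)|\ge1/2$ for some $\theta_*\notin\Sigma'$.

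On the complex disk $|\theta-\theta_*|\le L^{-2}/2$, the function $\varphi'$ is holomorphic and bounded by $T^2$. So on the real interval $|\theta-\theta_*|\le L^{-2}/4$, it is within $1/T$ of its Taylor polynomial $P$ of degree $\lceil5L\rceil$. Let $M\ge1/2$ be the maximum of $|P|$ on this interval. Markov's inequality for polynomials gives $|P'|\le CL^4M$ there. Thus $M/4\le|\varphi'|\le2M$ on a subinterval $\mathcal J$ of length $cL^{-4}$.

The image $\varphi(\mathcal J)$ has length $Y\ge M|\mathcal J|/4$. Therefore
$$\int_{\mathcal J}|e^{i\varphi}-\lambda|^2d\theta\ge\frac1{2M}\int_{\varphi(\mathcal J)}|e^{iy}-\lambda|^2dy\ge\frac cM\min(Y,Y^3)\ge c|\mathcal J|^3.\qquad\square$$

## 5. Decay of charged correlations

We can now prove the main result. Let $k_0$ be as in Lemma 3.2, and put $A=8k_0+61$. We have not tried to optimize this number.

**Theorem 5.1.** *Let $\beta>0$, let $Q$ be a real trigonometric polynomial, and let $F$ be a local polynomial of charge $q\ne0$. Let $n\in\mathbb Z$ and $t\in\mathbb R$, with $T=|n|+|t|\ge3$. Let $G$ be a Lipschitz function of the $\alpha_j$ with $|j|\le T/(\log T)^A$.*

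*(a) There is a constant $C=C(\beta,Q,F)$ such that*
$$\Big|\mathbb E\big[F(\tau^n\alpha(t))\overline{G(\alpha(0))}\big]\Big|\le C\|G\|\exp\Big(-\frac T{(\log T)^A}\Big).\tag{5.1}$$

*(b) If $|n-tv(\theta)|\ge\delta T$ for all $\theta$, where $\delta>0$, then the right side can be replaced by $C_\delta\|G\|e^{-c_\delta T}$.*

*Both statements hold under $\mathbb P$, and under $\mathbb P_p$ for all even $p\ge CT$.*

*Proof.* We may assume that $T$ is large and that $\|G\|\le1$. By gauge invariance we may replace $G$ by its component of charge $q$, which does not increase $\|G\|$. It suffices to estimate the right side of (3.6). For (a), put
$$W=TL^{-2k_0},\qquad D=\lceil WL^{-13}\rceil,\qquad \eta T=WL^{-15}.\tag{5.2}$$
Call a quantity *negligible* if it is $O(T^Ce^{-c\eta^4T})$. Since $\eta^4=L^{1-A}$, a negligible quantity satisfies the bound (5.1).

**Step 1: Active and passive points.** Divide the circle into
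$$\Gamma_1=\{X_1-X_0\ge W\},\qquad\Gamma_0=\{X_0-X_1\ge W\},\qquad\Sigma=\{|X_1-X_0|<W\}.$$
By Lemma 3.2, $\Sigma$ satisfies the hypothesis of Proposition 4.3. For a small constant $\kappa\in(0,1/4)$, to be fixed in Step 3, consider the strips
$$\mathcal A_\nu=\big\{(\theta,x):\theta\in\Gamma_\nu,\ |x-\tfrac12(X_0+X_1)(\theta)|\le\kappa W/2\big\}.$$
The strip $\mathcal A_\nu$ lies more than $W/4$ below $X_\nu$, and more than $W/4$ above $X_{1-\nu}$.

We call the points of $\Pi$ in these strips *active* and all others *passive*. The two families are independent. Let $M_\nu$ be the number of points in $\mathcal A_\nu$, and let $\zeta_{\nu,j}$ be their angles. Then $\mathbb EM_\nu=\kappa W\int_{\Gamma_\nu}m$. Given $M_0$ and $M_1$, the angles $\zeta_{\nu,j}$ are independent, with density proportional to $m$ on $\Gamma_\nu$. Define the centered potentials
$$H_\nu(\theta)=\sum_{j=1}^{M_\nu}K(\theta-\zeta_{\nu,j})-\kappa W\,K*(m1_{\Gamma_\nu})(\theta),\tag{5.3}$$
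and the events
$$\mathcal M=\{|M_\nu-\mathbb EM_\nu|\le D\ \text{ for }\nu=0,1\},$$
$$\mathcal H=\{|H_\nu(\theta_i)|\le\eta T\ \text{ for }\nu=0,1\text{ and all passive }i\}.$$
The complement of $\mathcal M$ has probability at most $Ce^{-cD^2/W}$. The complement of $\mathcal H$ has probability at most $CTe^{-c\eta^2T}$, by the estimate used for $e_i$ in Proposition 4.2. Both are negligible.

**Step 2: Freezing.** Put $\widetilde H_0=H_0$. Put $\widetilde H_1=H_1$ off $\Sigma$ and $\widetilde H_1=H_0$ on $\Sigma$. For each $\nu$, partition $I$ as follows:

- $I_\nu^0$ consists of the passive points with $|x_i-(X_\nu+\widetilde H_\nu)(\theta_i)|\le2\eta T$;
- $I_\nu^-$ consists of the passive points below this window, together with the points of $\mathcal A_\nu$;
- $I_\nu^+$ consists of the remaining points.

Let $Y$ be obtained from $F(\alpha^1)\overline{G(\alpha^0)}$ by replacing every $\alpha_j^\nu$ with its frozen version in (4.1), for these partitions. Then $|Y|\le C$. On $\mathcal H$ the partitions satisfy the hypothesis of Proposition 4.2, and so do all the indices involved. Hence
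$$\mathbb E\big[F(\alpha^1)\overline{G(\alpha^0)}\big]-\mathbb E[Y1_{\mathcal M}]\quad\text{is negligible}.\tag{5.4}$$
With the labels "active" and "passive" kept fixed, the same formulas define $Y$ for arbitrary real values of the passive $x_i$.

**Step 3: A change of variables.** Let $\omega(y)=\min(1,(2-|y|)_+)$. For $\theta\notin\Sigma$, put
$$\chi_\nu(\theta,x)=\omega\big(8(x-X_\nu(\theta))/W\big),\qquad \nu=0,1.$$
For $\theta\in\Sigma$, put $\chi_0(\theta,x)=\omega((x-X_0(\theta))/(2W))$ and $\chi_1=0$. The supports of $\chi_0$ and $\chi_1$ are disjoint, avoid the strips, and lie where $g=1$. Define
$$\Psi_\theta(x)=x+\sum_\nu H_\nu(\theta)\chi_\nu(\theta,x),\qquad h=\sum_\nu H_\nu\,\partial_x\chi_\nu,$$
$$J(\lambda)=\prod_{i\ \rm passive}\big(1+\lambda h(\theta_i,x_i)\big)=\sum_{d\ge0}J_d\lambda^d.$$

Condition on the active points and on the passive angles. The passive $x_i$ are then independent. The density of $x_i$ is constant on each interval $[u,u']$ supporting one of the functions $\chi_\nu(\theta_i,\cdot)$. The piecewise linear map $\Psi=\Psi_{\theta_i}$ fixes $u$ and $u'$. So for bounded Borel $f$ on $\mathbb R$,
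$$\int_u^{u'}f(x)\,dx=\int_u^{u'}f(\Psi(x))\Psi'(x)\,dx,$$
whether or not $\Psi$ is monotone. Applying this to each passive $x_i$ gives the exact identity
$$\mathbb E[Y1_{\mathcal M}]=\mathbb E\big[(Y\circ\Psi)\,J(1)\,1_{\mathcal M}\big].\tag{5.5}$$

We now bound $J$, which also justifies the integrability in (5.5). Since $\int h\,dx=0$, the exponential formula for Poisson processes gives, for $|\lambda|=2$,
$$\mathbb E\big[|J(\lambda)|^2\,\big|\,\text{active points}\big]=\exp\Big(4\iint h^2m\,d\theta\,dx\Big)\le\exp\Big(\frac{C_3}W\sum_\nu\|H_\nu\|_{L^2(\mathbb T)}^2\Big).\tag{5.6}$$
The constant $C_3$ does not depend on $\kappa$.

Given $M_\nu$, the function $H_\nu$ is a sum of $M_\nu$ independent centered elements of $L^2(\mathbb T)$, each of norm at most $2\|K\|_2$, plus a term of norm at most $|M_\nu-\mathbb EM_\nu|\,\|K\|_2$. On $\mathcal M$ we have $M_\nu\le2\beta\kappa W$ for large $T$. Apply the bounded differences inequality to the norm of the sum, and Bernstein's inequality to $M_\nu$. This yields
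$$\operatorname{Prob}\big(\|H_\nu\|_2>y,\ \mathcal M\big)\le Ce^{-cy^2/(\kappa W)},$$
with $c,C$ independent of $\kappa$. Fix $\kappa$ so small that the right side of (5.6) has bounded expectation on $\mathcal M$. Parseval's identity on $|\lambda|=2$ then gives
$$\|J_d1_{\mathcal M}\|_{L^2}\le C2^{-d}.\tag{5.7}$$
Moreover, for fixed passive points and fixed $M_0,M_1$, the coefficient $J_d$ is a polynomial of degree at most $d$ in the values of $H_0$ and $H_1$. By (5.3), it is a sum of functions each depending on at most $d$ active angles.

**Step 4: The transformed observable.** On $\mathcal H$, each $\Psi_{\theta_i}$ is increasing. It equals $x+\widetilde H_\nu(\theta_i)$ for $|x-X_\nu(\theta_i)|\le2\eta T$. So in $Y\circ\Psi$ the passive points are classified by the fixed windows $|x_i-X_\nu(\theta_i)|\le2\eta T$, independently of the active points.

Consider a point $i$ in the $\nu$-th window. The active angles enter $\log\widetilde w_i^\nu$ through $H_\nu(\theta_i)$, by (4.1), and through the displacement of $x_i$. Their total contribution is $H_\nu(\theta_i)-\widetilde H_\nu(\theta_i)$. This vanishes unless $\nu=1$ and $i$ belongs to
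$$Z=\{i\text{ passive}:\ \theta_i\in\Sigma,\ |x_i-X_1(\theta_i)|\le2\eta T\}.$$
Since $F$ and $G$ have charge $q$, on $\mathcal H$ we obtain
$$Y\circ\Psi=\prod_je^{-iq\zeta_{1,j}}\prod_je^{iq\zeta_{0,j}}\;\Theta(y),\qquad y=\big((H_1-H_0)(\theta_i)\big)_{i\in Z}.\tag{5.8}$$
The function $\Theta$ is determined by the passive points and by $M_0,M_1$. Its variables enter only through $F$, by multiplying the weights by $e^{y_i}$. By Proposition 4.1, $\Theta$ is holomorphic where all $|\operatorname{Im}y_i|<\pi/2$, and $|\Theta|\le C$ where all $|\operatorname{Im}y_i|\le\pi/4$.

Put $r=|Z|$. The event $r>8\beta\eta T$ depends only on the passive points and has negligible probability. Let $\psi$ be the convolution of $1_{[-2T,2T]}$ with the standard Gaussian density. Define $\widetilde Y$ by the right side of (5.8), with $\Theta$ replaced by
$$\widetilde\Theta(y)=1_{\{r\le8\beta\eta T\}}\,\Theta(y)\prod_{i\in Z}\psi(y_i).$$
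We use this definition both on and off $\mathcal H$. Then $|\widetilde Y|\le C$. Outside an event of negligible probability, $|\widetilde Y-Y\circ\Psi|\le CTe^{-T^2/2}$. By (5.4), (5.5), (5.7) and the Cauchy–Schwarz inequality, it remains to show that
$$\mathbb E\Big[\widetilde Y\,1_{\mathcal M}\sum_{d\le D}J_d\Big]\quad\text{is negligible}.\tag{5.9}$$

**Step 5: The observable has high degree.** Fix the passive points, with $r\le8\beta\eta T$, and fix $M_0,M_1$ satisfying $\mathcal M$. We work in $L^2$ of the independent active angles. Let $P_D$ be the orthogonal projection onto the closed span of the functions of at most $D$ angles. We claim that
$$\|P_D\widetilde Y\|\le e^{-D/4}.\tag{5.10}$$
The real function $\sum_{d\le D}J_d$ lies in the range of $P_D$. So (5.10) and (5.7) imply (5.9).

The function $\psi$ is entire, and $|\psi(y+iy')|\le e^{y'^2/2}\psi(y)$. Shifting each contour by $\pm i\pi/4$ in the Fourier transform of $\widetilde\Theta$, we get
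$$\widetilde\Theta(y)=\int_{\mathbb R^r}\widehat\Theta(\xi)e^{i\xi\cdot y}d\xi,\qquad|\widehat\Theta(\xi)|\le C(CT)^re^{-\pi\|\xi\|_1/4}.\tag{5.11}$$
Up to a constant of modulus one, the mode $\xi$ contributes to $\widetilde Y$ the product
$$\Omega_\xi=\prod_je^{i\varphi(\zeta_{1,j})}\prod_je^{-i\varphi(\zeta_{0,j})},$$
where $\varphi$ is given by (4.3) with the points $\theta_i$, $i\in Z$.

Suppose $\|\xi\|_1\le T$, and let $u_l\in[0,1]$ be the variances of the factors of $\Omega_\xi$. The arc of Proposition 4.3 is connected and avoids $\Sigma$, so it lies in one of the sets $\Gamma_\nu$. For that $\nu$, each of the $M_\nu$ factors has the same variance, which is at least $cL^{-12}/\int_{\Gamma_\nu}m$. Since $M_\nu\ge\mathbb EM_\nu-D$, for large $T$,
$$\sum_lu_l\ge c\kappa WL^{-12}-D\ge4D.\tag{5.12}$$
Write each factor as its mean plus a centered term, and expand. This is the orthogonal Hoeffding decomposition of $\Omega_\xi$. As the factors have modulus one,
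$$\|P_D\Omega_\xi\|^2=\sum_{|B|\le D}\prod_{l\in B}u_l\prod_{l\notin B}(1-u_l)\le2^D\prod_l\Big(1-\frac{u_l}2\Big)\le e^{-D}.$$
For $\|\xi\|_1>T$ we use $\|P_D\Omega_\xi\|\le1$. Then (5.11) gives
$$\|P_D\widetilde Y\|\le C(CT)^r\big(e^{-D/2}+e^{-T/2}\big).$$
By (5.2), $r\log(CT)\le CWL^{-14}=o(D)$. This proves (5.10), and with it part (a).

For (b), take $W=T\min(1,\delta\min a)$. Since $X_1-X_0=a(n-tv)$, the set $\Sigma$ is empty and one of the $\Gamma_\nu$ is the whole circle. Thus $Z=\emptyset$, and the only phase is $\varphi=-q\theta$. The factor $e^{-iq\zeta}$ has a fixed positive variance, so $\sum_l u_l\ge4D$ holds with $D=\lceil cW\rceil$ for small $c$. Take $\eta$ to be a small constant depending on $\delta$. The same five steps apply, and negligible quantities are now $O(e^{-c_\delta T})$. $\square$

**Remark 5.2.** The logarithmic loss comes from the quasi-particles with $v(\theta)$ close to $n/t$. They can influence the field at both space-time points, and Proposition 4.3 requires their angles to be confined to a set that shrinks with $T$. We do not know whether some loss of this kind is necessary.

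## 6. The field correlation

We first record what Theorem 5.1 says for $F=\alpha_0$.

**Corollary 6.1.** *For every $\beta$ and $Q$, the following hold.*

*(a) For $|t|\ge3$,*
$$\sum_n|S(n,t)|\le C\exp\big(-|t|/(\log|t|)^{A+1}\big).$$
*In particular, all spatial Fourier modes of $S$ obey this bound.*

*(b) The spectral function $\sum_n\int e^{-i(kn+\omega t)}S(n,t)\,dt$ is smooth in $(k,\omega)$, and it belongs to every Gevrey class of order $s>1$.*

*(c) Fix $h\in\mathbb R$ and let $R\ge1$. Draw the initial data from the probability measure proportional to $\exp(h\sum_{|j|\le R}\operatorname{Re}\alpha_j)\,d\mathbb P$. Then $\sum_n|\mathbb E\,\alpha_n(t)|$ obeys the bound in (a) whenever $|t|\ge3$ and $|t|/(\log|t|)^{A+1}\ge R$, with $C$ independent of $R$.*

*Proof.* The sum over $n$ of $\exp(-T/(\log T)^A)$ is at most $C\exp(-|t|/(2(\log|t|)^A))$. This gives (a). It also gives (c), since the density $G$ of the initial measure satisfies $\|G\|\le e^{CR}$. For (b), note that $|S(n,t)|\le C_s\exp(-T^{1/s})$. The moments of $|S|$ of order $j$ are therefore at most $C_s^{j+1}(j!)^s$, after enlarging $C_s$. $\square$

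Finally, we show that in thermal equilibrium the estimate in (a) is sharp up to the logarithm.

**Theorem 6.2.** *Let $\beta>0$ and $Q=\gamma\cos\theta$ with $\gamma\ne0$. Then for $|t|\ge3$,*
$$ce^{-C|t|}\le\sup_n|S(n,t)|\le\sum_n|S(n,t)|\le C\exp\Big(-\frac{|t|}{(\log|t|)^{A+1}}\Big).\tag{6.1}$$

*Proof.* Only the lower bound remains. The Gibbs weight is $\exp(\gamma\sum_j\operatorname{Re}\alpha_{j-1}\bar\alpha_j)$, so $\mathbb P$ is a stationary reversible Markov chain. Its transition operator $\mathcal P$ is compact, self-adjoint and gauge invariant.

On functions of charge one, $\mathcal P$ acts on the radial part with kernel $I_1(\gamma|z||z'|)$, up to positive radial factors. Here $I_1$ is the modified Bessel function, so this kernel has a strict sign. By the Perron–Frobenius theorem, $\mathcal P$ has on this subspace a simple eigenvalue $\lambda\ne0$ whose unit eigenfunction $e$ has positive radial part. The rest of the spectrum has modulus at most some $\lambda_2\in(0,|\lambda|)$. In particular, $e$ is not orthogonal to the function $z\mapsto z$.

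Let $F$ and $G$ be bounded functions of charge one, depending on the sites $[-r,r]$ and $[-r',r']$ respectively. Put $F_-=\mathbb E[F\mid\alpha_{-r}]$ and $G_+=\mathbb E[G\mid\alpha_{r'}]$. For $n\ge r+r'$, the Markov property gives $\mathbb E[(F\circ\tau^n)\overline G]=\langle\mathcal P^{n-r-r'}F_-,G_+\rangle$. Hence
$$\Big|\mathbb E[(F\circ\tau^n)\overline G]-\lambda^{n-r-r'}\langle F_-,e\rangle\overline{\langle G_+,e\rangle}\Big|\le2\lambda_2^{n-r-r'}\sup|F|\sup|G|.\tag{6.2}$$
This also holds for $0\le n<r+r'$, because $\lambda_2<|\lambda|\le1$.

Let $\alpha^{(r)}(t)$ be the solution whose initial data are set to zero outside $[-r,r]$, with $\alpha^{(-1)}=0$. Write
$$\alpha_0(t)=\sum_{r\ge0}\big(\alpha_0^{(r)}(t)-\alpha_0^{(r-1)}(t)\big).$$
The $r$-th term has charge one and depends on the sites $[-r,r]$. By Lemma 2.1 it is bounded by $2(6|t|)^r/r!$. Summing (6.2) over $r$ and $r'$, we find functions $f_1,f_2$, bounded by $Ce^{C|t|}$, such that for $n\ge0$,
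$$\mathbb E\big[\alpha_n(t)\overline{\alpha_0(s)}\big]=\lambda^nf_1(t)f_2(s)+O\big(\lambda_2^ne^{C(|t|+|s|)}\big).\tag{6.3}$$
Moreover, $f_1(0)f_2(0)=|\langle z,e\rangle|^2>0$.

For $s=t$ the left side of (6.3) does not depend on $t$, by stationarity. Dividing by $\lambda^n$ and letting $n\to\infty$ gives $f_1(t)f_2(t)=f_1(0)f_2(0)$. Therefore $|f_1(t)|\ge ce^{-C|t|}$.

Now put $s=0$ and $n=\lceil C'|t|\rceil$ in (6.3). For large $C'$, the error is at most half of the main term. This gives $|S(n,t)|\ge ce^{-C|t|}$, and proves (6.1) and (1.4). $\square$
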